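\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\B}{{\mathfrak B}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
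\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\YD}{YD}

\begin{document}
\title[Extensions and deformations of quasi-Hopf algebras]
{Nilpotent extensions and deformations of radically graded quasi-Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etingof and Gelaki classified the radically graded finite dimensional
quasi-Hopf algebras over $\C$ with radical of prime codimension. We extend
their structure theory to arbitrary codimension, and to quasi-Hopf algebras
whose radical is not a quasi-Hopf ideal. First, if $I$ is a nilpotent
quasi-Hopf ideal of $H$ and $H/I$ is Morita equivalent to a basic quasi-Hopf
algebra, then $H$ is twist equivalent to the bosonization of a Nichols algebra
over $H/I$. Second, we prove a nonsemisimple form of Ocneanu rigidity: if one
member of a connected family of quasi-Hopf algebras is Morita equivalent to a
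basic one, then all members are Morita equivalent. Both results rest on a parity
theorem for the homology of finite Nichols algebras, proved by Hodge theory.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{eg} Etingof and Gelaki determined the class $RG(p)$ of radically graded
finite dimensional complex quasi-Hopf algebras with radical of prime codimension
$p>2$. Up to twist it consists of duals of the pointed Hopf algebras of
\cite[Theorem 1.3]{as}, two semisimple algebras $H_\pm(p)$, and the algebras
$A(q)$ of dimension $p^3$. They treated the liftings of these algebras in
\cite{eg3}.

Later Angiono \cite{a} classified basic quasi-Hopf algebras over cyclic groups
of order prime to $210$, and the graded ones over abelian groups were described
in \cite{ag,hlyy}. Pointed Hopf algebras with abelian group are cocycle
deformations of graded ones by \cite{agi}. These results depend on the
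classification of Nichols algebras of diagonal type.

This structure theory requires the radical to be a quasi-Hopf ideal, which fails
already for the small quantum group $u_q(\mathfrak g)$. There are two natural
ways to go further. One is to replace the radical by any nilpotent quasi-Hopf
ideal. For Hopf algebras this was proposed, in dual form, by Andruskiewitsch and
Cuadra \cite{ac}; see \cite{aa} for Nichols algebras arising in this way. The
other is to replace liftings by arbitrary deformations and degenerations.

We carry out both for {\em admissible} quasi-Hopf algebras, defined in 2.1. This
class is closed under Morita equivalence, by which we always mean Morita
equivalence of tensor categories. It contains all basic quasi-Hopf algebras,
over any finite group and with any associator, and hence all finite dimensional
pointed Hopf algebras.

The paper is organized as follows. Section 2 collects the facts we use about
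tensor categories, Verma modules, perverse sheaves and Hodge modules.

In Section 3 we prove that no simple object occurs in both the even and the odd
homology of a finite Nichols algebra in a unitary modular category. No
classification of Nichols algebras is used. We deduce the following for a finite
dimensional quasi-Hopf algebra $H$ with a nilpotent quasi-Hopf ideal $I$ such
that $H/I$ is admissible.

(a) $H$ is twist equivalent to $\gr_IH$, which is the bosonization of the
Nichols algebra of a semisimple Yetter--Drinfeld module over $H/I$.

(b) $H$ is Morita equivalent to a radically graded quasi-Hopf algebra.

(c) The Drinfeld double of $H$ has no cohomology in odd degrees.

The case of basic $H$ is a step in the proof. It gives
\cite[Conjecture 5.11.10]{egno}, that pointed finite tensor categories are
generated by objects of length two. The Hopf algebra version of that conjecture
is the subject of the recent preprint \cite{pre}, whose text was not available
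to us; we claim no priority for it.

In Section 4 we show that if a connected family of quasi-Hopf algebras has one
admissible member, then all its members are Morita equivalent. In particular,
up to Morita equivalence the list of \cite{eg} is closed under nilpotent
extensions, deformations and degenerations. We do not know whether admissibility
can be dropped; see Remark \ref{last}.

\section{Preliminaries}

The ground field is $\C$ unless another is named. We follow the terminology of
\cite{egno}. Tensor subcategories are full and closed under subquotients.

\subsection{}
The finite tensor categories Morita equivalent to $\cC$ are the categories
${}_A\cC_A$ of bimodules over indecomposable exact algebras $A\in\cC$. They have
the same center $\cZ(\cC)$ and the same Frobenius--Perron dimension. By
\cite{csz}, an algebra in $\cC$ is exact if and only if it has no nonzero
nilpotent ideal, if and only if it is a product of simple algebras.

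The category $\cC$ has the Chevalley property if its semisimple objects form a
tensor subcategory, its {\em fusion part}. We call $\cC$ {\em admissible} if it
is Morita equivalent to a category with the Chevalley property whose fusion part
$\cS$ is unitary. Then $\cZ(\cS)$ is a unitary modular category. A quasi-Hopf
algebra $H$ is admissible if $\Rep(H)$ is. The categories
${\rm Vec}_G^\omega$ are unitary, as are all weakly group-theoretical fusion
categories \cite{ghr}.

\subsection{}
For Hopf algebras in braided categories see \cite{be,hs}. We call such a Hopf
algebra {\em finite} if it has finite length, and {\em connected} if it is
conilpotent as a coalgebra. The Nichols algebra $\B(V)$ is the image of the
tensor algebra $T(V)$ in the shuffle algebra $T^c(V)$.

If $R$ is a Hopf algebra in $\cZ(\cD)$, the left $R$-comodules in $\cD$ form a
tensor category ${}^R\cD$. Its center is the category $\YD(R)$ of
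Yetter--Drinfeld modules in $\cZ(\cD)$. Conversely, if a tensor subcategory
$\cD$ of a finite tensor category $\cC$ admits a tensor retraction $\cC\to\cD$,
then $\cC\cong{}^R\cD$ for some $R$ \cite[Section 5]{blv}.

For a left module, respectively comodule, $M$ over $B=\B(V)$ we write
$\Tor_k(M)=\Tor_k^B(\one,M)$ and $\Cotor^k(M)=\Cotor^k_B(\one,M)$. They are
objects of the ambient category, computed by the bar and cobar complexes. Thus
$\Tor_0(\one)=\one$, $\Tor_1(\one)=V$, and $\Tor_2(\one)$ is the object of
minimal relations of $B$.

\subsection{}\label{verma}
Let $\cZ$ be a unitary modular category and $B=\B(V)$ a finite Nichols algebra in
$\cZ$. Its top component $\Lambda=B_N$ is invertible, and the socle of a free
module $B\ot Y$ is $\Lambda\ot Y$.

The braided finite tensor category $\YD(B)$ is nondegenerate \cite{sh}, hence
unimodular \cite[Section 8.10]{egno}. Its double dual functor is isomorphic to
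the identity as a linear functor, so the same holds for its Nakayama functor
\cite[Section 4]{fss}. Hence there are linear forms $\tau$ on the endomorphism
algebras of the projective objects such that $\tau(fg)=\tau(gf)$, and the
resulting pairings are nondegenerate.

Put $O=\C[[x]]$. Let $\cZ^{\rm gr}$ be the category of $\Z$-graded objects of
$\cZ$. Let $\cN$ be the analogous category in which the multiplicity spaces are
finitely generated $O$-modules. We make $\cV=\cZ^{\rm gr}\oplus\cN$ a braided
monoidal category as follows. The product of two objects of $\cN$ is zero. For
$X\in\cZ^{\rm gr}$ of degree $d$ and $M\in\cN$, the braiding $c_{X,M}$ is
multiplied by $e^{dx}$. All other structure is inherited from $\cZ$.

Let $\wt\cO$ be the category of Yetter--Drinfeld $B$-modules in $\cV$ which lie
in $\cN$. Its $O$-free objects are called lattices. Its objects killed by $x$
form the category $\cO$ of graded objects of $\YD(B)$. The forgetful functor to
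comodules has a left adjoint, and the one to modules has a right adjoint, both of
the form $X\mapsto B\ot X$. So projective objects are summands of objects
$B\ot B^*\ot X$, and those of $\cO$ lift to projective lattices. In the rigid
category $\cO$ projectives and injectives coincide. They are free as modules and
cofree as comodules.

A {\em weight} $\la$ is a simple object $Y_\la\in\cZ$ placed in a degree
$|\la|\in\Z$. We write $[M]_\la$ for the corresponding multiplicity space of $M$.
Applying the two adjoints to $Y_\la\ot O$ with the trivial structure gives the
Verma and co-Verma lattices $\wt M(\la)$ and $\wt\nabla(\la)$. Their reductions
modulo $x$ satisfy
\[
\Hom(M(\la),M)=[\Cotor^0(M)]_\la,\qquad
\Hom(M,\nabla(\la))=[\Tor_0(M)]_\la^*
\]
for $M\in\cO$. Also $\Hom(\wt M(\la),\wt\nabla(\mu))=0$ for $\la\ne\mu$.

If $M\in\cO$ is cofree as a comodule, its map to the co-Verma module of its
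lowest component is surjective, with cofree kernel. Iterating, we get a finite
functorial filtration of $M$ with
\begin{equation}\label{flag}
\gr M=\textstyle\bigoplus_\la\nabla(\la)\ot[\Cotor^0(M)]_\la .
\end{equation}

The Shapovalov map $s_\la:\wt M(\la)\to\wt\nabla(\la)$ is the morphism equal to
the identity in the lowest degree. As an endomorphism of $B\ot Y_\la\ot O$ it is
a polynomial in $e^x$ with constant term $1$, so it is injective. The Jantzen
filtrations $J^kM(\la)$ and $J_k\nabla(\la)$ are the images modulo $x$ of
$s_\la^{-1}(x^k\wt\nabla(\la))$ and of
$\wt\nabla(\la)\cap x^{-k}s_\la\wt M(\la)$. The map $x^{-k}s_\la$ induces an
isomorphism
\[
s_k:\gr^kM(\la)\to\gr_k\nabla(\la).
\]
The modules $L(\la)=\gr^0M(\la)$ are the simple objects of $\cO$, and they remain
simple in $\YD(B)$. Let $a(\la)$ be the largest $k$ with $\gr^kM(\la)\neq0$. Then
$z_\la=x^{a(\la)}s_\la^{-1}$ is a morphism $\wt\nabla(\la)\to\wt M(\la)$.

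\subsection{}\label{ks}
Consider an abelian braided category with biexact tensor product, and a bialgebra
$A=\bigoplus_{n\ge0}A_n$ in it with $A_0=\one$. Kapranov and Schechtman
\cite[Theorems 3.3.1 and 3.3.3]{ks} attach to $A$ perverse sheaves on the spaces
$X_n=\Sym^n\C$, with values in that category and smooth along the diagonal
strata. They have the following properties.

They are factorizable: near a sum of disjoint divisors they are external
products, with monodromy given by the braiding. The stalk and the costalk at the
origin are the degree $n$ parts of the bar and cobar complexes of $A$. They are
given by explicit complexes, functorial in $A$, whose stalks are sums of tensor
products of the $A_i$. For $A=\B(V)$ they are the intermediate extensions of the
local systems $V^{\ot n}$, twisted by the sign character.

\subsection{}
We use mixed Hodge modules \cite{sa} with complex coefficients, as in
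\cite{dv1,dv2}. A polarized pure module is semisimple as a perverse sheaf. We
need two further facts.

(H1) Let $f$ be a regular function on a smooth variety, $j$ the inclusion of
$\{f\ne0\}$, and $I$ a polarized Hodge module of weight $w$ on $\{f\ne0\}$. The
canonical map $j_!(I\ot f^s)\to j_*(I\ot f^s)$ over $\C[[s]]$ defines Jantzen
filtrations as above. Then $J^kj_!I=W_{w-k}j_!I$. The polarization of $I$
identifies $j_*I$ with the Hermitian dual of $j_!I$, and the isomorphism
$\gr^kj_!I\to\gr_kj_*I$ is then a polarization. The statement on weights is due
to Beilinson and Bernstein \cite{bb}, and the one on polarizations to Davis and
Vilonen \cite{dv1}, \cite[Theorem 3.7]{dv2}.

(H2) Let $P$ be pure of weight $w$ on $X_n$ and smooth along a stratification
invariant under dilations. Then the $i$th cohomology of its stalk and of its
costalk at the origin is pure of weight $w+i$. Indeed, these complexes also
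compute $R\Gamma(X_n,P)$ and $R\Gamma_c(X_n,P)$, so their weights are bounded on
both sides.

\section{Quasi-Hopf algebras with a nilpotent quasi-Hopf ideal}

\subsection{The main result}
Everything in this paper rests on the following theorem.

\begin{theorem}\label{parity}
Let $B$ be a finite Nichols algebra in a unitary modular category $\cZ$. There
are nonzero complex numbers $D(Y)$, indexed by the simple objects of $\cZ$, such
that $(-1)^kD(Y)/D(\one)>0$ whenever $Y$ occurs in $\Tor_k(\one)$ or in
$\Cotor^k(\one)$. In particular, no simple object occurs in two degrees of
different parity.
\end{theorem}

We prove it in \ref{pfparity}. In \ref{pflevi} we derive from it the following
classification.

\begin{theorem}\label{levi}
Let $\cC$ be a finite tensor category, and $\cD$ an admissible tensor subcategory
containing all simple objects of $\cC$.

(i) There is an equivalence $\cC\cong{}^{\B(W)}\cD$, identical on $\cD$, where
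$W\in\cZ(\cD)$ has a finite Nichols algebra. The object $W$ is semisimple, and
unique up to isomorphism.

(ii) If $\cD$ is Morita equivalent to a category with unitary fusion part $\cS$,
then $\cC$ is Morita equivalent to ${}^{\B(P)}\cS$ for some $P\in\cZ(\cS)$. In
particular, $\cC$ is admissible.

(iii) $\Ext^k_{\cZ(\cC)}(\one,\one)=0$ for all odd $k$.
\end{theorem}

\begin{corollary}
Let $H$ be a finite dimensional quasi-Hopf algebra and $I$ a nilpotent quasi-Hopf
ideal with $H/I$ admissible. Then $H$ and $\gr_IH$ are twist equivalent to the
same bosonization of a Nichols algebra over $H/I$.
\end{corollary}

\begin{proof}
Theorem \ref{levi} gives $\Rep(H)\cong\Rep(H')$, where $H'$ is the bosonization
of $\B(W)^*$. So $H$ is isomorphic to a twist of $H'$. The ideal $I$ is the
annihilator of $\Rep(H/I)$, so it corresponds to the part of $H'$ of positive
degree. As $H'$ is generated in degrees $0$ and $1$, $\gr_IH$ is a twist of $H'$
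too.
\end{proof}

\subsection{Proof of Theorem \ref{levi}}\label{pflevi}
That a lifting is detected by a map from relations to generators was observed in
\cite{akm}. For the link between rigidity and generation in degree one see
\cite{me}.

\begin{lemma}\label{nichols}
Let $Q$ be a finite connected Hopf algebra in a unitary modular category, and $P$
its primitive subobject. Then $Q\cong\B(P)$.
\end{lemma}

\begin{proof}
The Hopf algebra $\gr Q$, for the coradical filtration, contains $\B(P)$. So
$\B(P)$ is finite. Suppose that $T(P)\to Q$ does not kill the defining ideal of
$\B(P)$, and take the lowest degree in which this happens. The image of this
component of the ideal is primitive, so we get a nonzero map
$\Tor_2(\one)\to P=\Tor_1(\one)$. This contradicts Theorem \ref{parity}. We
obtain a Hopf algebra map $\B(P)\to Q$. It is injective, being injective on
primitives.

This proves the lemma when $Q$ is generated by primitives. In general
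$(\gr Q)^*$ is generated by its degree one part $P^*$, so it is a Nichols
algebra. Primitives of a Nichols algebra map isomorphically to indecomposables,
so $(\gr Q)^*=\B(P^*)$. Hence $Q$ and $\B(P)$ have the same length.
\end{proof}

The use of invariant third cohomology in the next proof follows \cite{eg3,aam}.

\begin{lemma}\label{chev}
If $\cC$ has the Chevalley property and unitary fusion part $\cS$, then
$\cC\cong{}^{\B(V)}\cS$ for some $V\in\cZ(\cS)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the socle functor of $\cC$. It commutes with tensoring by objects
of $\cS$ on either side. Let $\widehat\cC$ be the finite tensor category of
objects of $\cC$ equipped with a half-braiding with $\cS$. The forgetful functor
$\widehat\cC\to\cC$ is surjective, since $\cZ(\cC)\to\cC$ factors through it. So
it preserves injectives.

Let $E$ be the injective hull of $\one$ in $\widehat\cC$. Since $\cZ(\cS)$ is
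semisimple, $\sigma E=\one$. Hence $E\ot X$ is the injective hull in $\cC$ of any
$X\in\cS$. Let $R=\gr E\in\cZ(\cS)$, for the socle filtration, and $V=R_1$. By
injectivity there is a unital multiplication $m:E\ot E\to E$ in $\widehat\cC$,
not necessarily associative. It respects the filtration.

We claim that $R=\B(V)$ as an algebra. The first derived functor of $\sigma$
sends $X\in\cS$ to $V\ot X$. So for any $M\in\cC$ with an increasing filtration
with semisimple quotients we have connecting maps
$\partial:\gr_nM\to V\ot\gr_{n-1}M$. They are natural, and on tensor products
they obey the Leibniz rule, with $V$ moved by its half-braiding. For the socle
filtration they are injective when $n>0$. Thus the maps $\partial^n$ embed $R$
into $T^c(V)$ as a subalgebra. It is also a subcoalgebra, because $E/E_{k-1}$
embeds into $E\ot R_k$. Lemma \ref{nichols} now proves the claim.

Next we make $m$ associative. Let $F_n$ denote the tensor product filtrations.
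Suppose that $\alpha=m(m\ot1)-m(1\ot m)$ vanishes on $F_{n-1}$, where $n\ge1$.
Then $\alpha$ maps $F_n$ into $\sigma E=\one$, and defines
$\bar\alpha:(R_{>0}^{\ot3})_n\to\one$. Restricting the identity
\[
m(\alpha\ot1)+m(1\ot\alpha)=
\alpha(m\ot1\ot1)-\alpha(1\ot m\ot1)+\alpha(1\ot1\ot m)
\]
to $F_n$ shows that $\bar\alpha$ is a cocycle on the bar complex of $R$. By
Theorem \ref{parity}, $\Hom(\Tor_3(\one),\one)=0$. So $\bar\alpha$ is the
coboundary of a map $(R_{>0}^{\ot2})_n\to\one$. By injectivity this map extends
to $g:E\ot E\to E$ vanishing on $F_{n-1}+\one\ot E+E\ot\one$. For the appropriate
sign, the associator of $m\pm g$ vanishes on $F_n$. After finitely many steps $m$
is associative.

Now $X\mapsto E\ot X$ is a lax monoidal functor $\cS\to\cC$. Its left adjoint is
exact, oplax monoidal, and the identity on $\cS$. By exactness its oplax
structure is invertible, so it is a tensor retraction. Thus $\cC\cong{}^Q\cS$.
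The Hopf algebra $Q$ is connected, since all simple comodules are trivial, and
Lemma \ref{nichols} applies.
\end{proof}

We now prove the theorem. Choose an indecomposable exact algebra $A\in\cD$ such
that $\cD'={}_A\cD_A$ has the Chevalley property, with unitary fusion part $\cS$.
The algebra $A$ is simple in $\cD$, hence in $\cC$, so it is exact in $\cC$. Put
$\cC'={}_A\cC_A$. In a nonzero bimodule, the largest subobject lying in $\cD$ is
a nonzero subbimodule. So $\cD'$ contains all simple objects of $\cC'$. By
Lemma \ref{chev}, $\cC'={}^{\B(P)}\cS$, which is (ii).

The subcategory $\cD'$ corresponds to a Hopf subalgebra of $\B(P)$. By
Lemma \ref{nichols} this is $\B(V)$, where $P=V\oplus U$. The projection onto
$\B(V)$ gives $\B(P)=R\#\B(V)$ and $\cC'={}^R\cD'$. Here $R$ is a Hopf algebra in
$\YD(\B(V))=\cZ(\cD')$, graded by the degree in $U$ and generated by $W=R_1$.

As in \cite{hs}, $R$ is a Nichols algebra. Indeed, the $\B(V)$-coinvariants of
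any primitive subobject of $R$ are primitive in $\B(P)$, so they lie in $U$.
Hence $R$ has no primitives in degrees above $1$. Moreover $W$, graded by the
degree in $V$, is generated by its lowest component $U$ and has no other
coinvariants. So it is a direct sum of modules $L(\la)$.

Let $A'\in\cD'$ be the internal endomorphism algebra of the object $A$ of the
$\cD'$-module category $\cD_A$. It is also the one computed in $\cC'$. So
$\cD={}_{A'}\cD'_{A'}$ and $\cC={}_{A'}\cC'_{A'}$ \cite[Section 7.12]{egno}.
Therefore $\cC={}^R\cD$, with $R=\B(W)$ transported by
$\cZ(\cD')\cong\cZ(\cD)$. The first derived functor of the right adjoint of
$\cD\to\cC$ restricts on $\cD$ to the bimodule functor $W\ot-$, so $W$ is unique.
This proves (i).

For (iii) we have $\cZ(\cC)=\YD(B)$ with $B=\B(P)$. Take a projective resolution
$P_\bullet$ and an injective resolution $I^\bullet$ of $\one$ in $\cO$, and
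forget the gradings. The complex $\Hom(P_\bullet,I^\bullet)$ computes
$\Ext^*(\one,\one)$. By \eqref{flag} it has a filtration, finite in each degree,
with associated graded complex
$\Hom_{\cZ(\cS)}(\Tor_0(P_\bullet),\Cotor^0(I^\bullet))$. The $k$th cohomology of
the latter is
\[
\textstyle\bigoplus_{i+j=k}\Hom(\Tor_i(\one),\Cotor^j(\one)),
\]
which vanishes for odd $k$ by Theorem \ref{parity}. \qed

\subsection{Proof of Theorem \ref{parity}}\label{pfparity}
We keep the notation of \ref{verma}. The numbers $D$ will be defined by the trace
$\tau$, and their signs will be controlled by (H1).

We first turn modules into perverse sheaves. For small quantum groups this was
done in \cite{bfs}, and the general case is suggested in the introduction of
\cite{ks}. Fix a weight $\nu$ with $n=|\nu|\ge0$. Let $j_m:U_m\to X_n$ be the
locus of divisors containing $0$ with multiplicity exactly $m$. Inside its
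closure, which is an affine space, $U_m$ is given by $f_m\ne0$, where $f_m$ is
the product of the other $n-m$ points. For $|\mu|=m$, let $I_\mu$ be the
intermediate extension to $U_m$ of the local system
$\Hom(Y_\nu,V^{\ot(n-m)}\ot Y_\mu)$, twisted by the sign character.

\begin{lemma}\label{loc}
For $0\le|\nu|<\ell$, where $\ell$ is as large as we wish, there are exact linear
functors $F_\nu$ from $x$-torsion objects of $\wt\cO$ in nonnegative degrees to
perverse sheaves on $X_n$, with the following properties, natural in $M$.

(a) At the origin, $H^{-k}$ of the stalk of $F_\nu(M)$ is $[\Tor_k(M)]_\nu$, and
$H^k$ of the costalk is $[\Cotor^k(M)]_\nu$.

(b) Near a point of $U_m$, where $X_n$ is locally $X_m\times U_m$, we have
\[
F_\nu(M)=\textstyle\bigoplus_{|\mu|=m}F_\mu(M)\boxtimes I_\mu .
\]

(c) Modulo any power of $x$, $F_\nu$ sends $s_\mu$ to the canonical map
$j_{m!}(I_\mu\ot f_m^s)\to j_{m*}(I_\mu\ot f_m^s)$. Here $m=|\mu|$ and
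$x=\gamma s$, with a fixed constant $\gamma=\pm2\pi{\rm i}$.
\end{lemma}

\begin{proof}
Since $M\ot M=0$, the object $\one\oplus M$ is a Hopf algebra in Yetter--Drinfeld
modules, with $M$ primitive. Its bosonization $A=B\oplus(M\ot B)$ is a bialgebra
in the $x$-torsion part of $\cV$. Regrade $A$ by putting $M_k$ in degree
$\ell+k$. Take the sheaf on $X_{\ell+n}$ given by \ref{ks}, and the multiplicity
space of $Y_\nu$ in its $\cN$-component. By the explicit construction, this is an
exact linear functor of $M$.

By factorization, this sheaf is supported on the divisors having a point of
multiplicity at least $\ell$. That point is unique. So these divisors form the
image of a finite injective map from $\C\times X_n$, and the sheaf is constant
along $\C$. Restrict it to $\{0\}\times X_n$ and shift by $[-1]$. This is
$F_\nu(M)$.

The object $M\ot B$ is free as a right $B$-module and cofree as a right comodule.
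So the $\cN$-components of the bar and cobar complexes of $A$ compute
$\Tor_*(M)$ and $\Cotor^*(M)$, shifted by one. This gives (a), and (b) is
factorization.

Let $M$ be $\wt M(\mu)$ or $\wt\nabla(\mu)$ modulo $x^r$. Then $F_\nu(M)$ is
supported on the closure of $U_m$. On $U_m$ it equals $I_\mu\ot f_m^s$ modulo
$s^r$, since the monodromy of a point around $0$ has been multiplied by $e^x$.
The first module is free and the second is cofree. So by (a) and (b) the stalks,
respectively costalks, vanish outside $U_m$. Finally, $F_\nu(s_\mu)$ is the
identity on $U_m$. This gives (c).
\end{proof}

The local systems above are unitary. So each $I_\mu$ is a polarized Hodge module,
which we normalize to have weight $0$ by giving its local system the type
$(0,m-n)$. By (c) and (H1), $F_\nu(M(\mu))=j_{m!}I_\mu$ is a mixed Hodge module,
and $F_\nu(\gr^kM(\mu))$ is pure of weight $-k$, polarized by $\gamma^ks_k$.

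\begin{lemma}
The modules $\gr^kM(\la)$ are semisimple.
\end{lemma}

\begin{proof}
Let $|\la|=0$ and $G=\gr^kM(\la)$. The sheaves $F_\nu(G)$ are semisimple. So by
(a) the functors $\Tor_0$ and $\Cotor^0$ are exact on subquotients of $G$. The
natural map $\Cotor^0\to\Tor_0$ is an isomorphism on simple modules, hence on
$G$. Thus $G$ is a quotient of a sum of Verma modules and embeds in the
corresponding sum of co-Verma modules, the composite being a sum of Shapovalov
maps.
\end{proof}

Every nonzero submodule of $M(\la)$ contains $\Lambda\ot Y_\la$. So $M(\la)$ has
a simple socle $L'(\la)$, whose top component determines $\la$. By the lemma,
$L'(\la)=J^{a(\la)}M(\la)$. This is the image of $z_\la$ modulo $x$.

Let $\iota_\la:M(\la)\to T(\la)$ be an injective hull. The module $T(\la)$ is
free over $B$, so any simple subobject of its lowest component generates a Verma
submodule. Since its socle is $L'(\la)$, its lowest component is exactly $Y_\la$.
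As it is also cofree, there is a surjection $\pi_\la:T(\la)\to\nabla(\la)$ with
$\pi_\la\iota_\la=s_\la$. Being indecomposable and projective, $T(\la)$ has a
simple top. So the tops of $T(\la)$ and $\nabla(\la)$ are both
$\gr_{a(\la)}\nabla(\la)\cong L'(\la)$. Put
\[
\omega_\la=\iota_\la z_\la\pi_\la\in\End T(\la),\qquad D(\la)=\tau(\omega_\la).
\]

For a homogeneous endomorphism $f$ of $T(\la)$, the map $\omega_\la f$ is zero if
$\deg f\ne0$, and is a multiple of $\omega_\la$ if $\deg f=0$. As $\tau$ is
nondegenerate, $D(\la)\ne0$. All our constructions commute with the shift of
degrees, and $\tau$ ignores the grading. So $D(\la)$ {\em depends only on}
$Y_\la$.

Let $|\mu|>|\la|$, and put
\[
S=\Hom(M(\mu),M(\la)),\quad S'=\Hom(\nabla(\la),\nabla(\mu)),\quad
a=a(\la),\quad b=a(\mu)-1.
\]
Assume $S\ne0$. Comparing top degrees, we see that every $\phi\in S$ kills the
socle $J^{b+1}M(\mu)$, so $b\ge0$. Likewise every $\psi\in S'$ has its image in
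the maximal submodule $J_b\nabla(\mu)$. Since the layers are semisimple, $\phi$
and $\psi$ induce maps
\begin{align*}
\phi_0&:L(\mu)\to\gr^1M(\la), & \psi_0&:\gr_1\nabla(\la)\to L(\mu),\\
\phi_1&:\gr^bM(\mu)\to\gr^aM(\la), & \psi_1&:\gr_a\nabla(\la)\to\gr_b\nabla(\mu).
\end{align*}
The composites
\[
c(\phi,\psi)=\psi_0s_1\phi_0,\qquad \kappa(\phi,\psi)=\phi_1s_b^{-1}\psi_1s_a
\]
are endomorphisms of $L(\mu)$ and of $L'(\la)$, hence scalars.

\begin{lemma}\label{trace}
One has $\kappa(\phi,\psi)D(\la)=-c(\phi,\psi)D(\mu)$.
\end{lemma}

\begin{proof}
Let $\wt T$ be a projective lattice with reduction $T$. For any lattice $\wt X$
with reduction $X$ we have
$\Ext^1_{\wt\cO}(\wt X,T)=\Ext^1_{\cO}(X,T)=0$. By Nakayama's lemma
$\Ext^1(\wt X,\wt T)=0$, so all morphisms $X\to T$ lift. Morphisms out of $T$
lift by projectivity. So we may lift $\iota$ and $\pi$ for both weights, keeping
$\pi\iota=s$. We also lift $\iota_\la\phi$ and $\psi\pi_\la$ to
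\[
u:\wt M(\mu)\to\wt T(\la),\qquad v:\wt T(\la)\to\wt\nabla(\mu).
\]
Then $vu=\epsilon s_\mu$ for some $\epsilon\in O$.

To compute $\epsilon$, view $u$ as a vector in $[\wt T(\la)]_\mu$ and $v$ as a
functional on it. Lift $\phi$ to any vector $w\in[\wt M(\la)]_\mu$, and $\psi$ to
any functional $w'$ on $[\wt\nabla(\la)]_\mu$. Both $u-\iota_\la w$ and
$v-w'\pi_\la$ are divisible by $x$. Moreover $\pi_\la u=0$ and $v\iota_\la=0$,
since $\la\neq\mu$. Hence, writing $c=c(\phi,\psi)$,
\[
0\equiv(v-w'\pi_\la)(u-\iota_\la w)=\epsilon+w's_\la w\equiv\epsilon+cx
\pmod{x^2}.
\]

Since $\phi$ kills the socle and $\psi$ misses the top, the morphisms $uz_\mu$
and $z_\mu v$ are divisible by $x$. We compute $\tau$ of the reduction of
$f=x^{-1}uz_\mu v$ in two ways.

First, $f=u\circ x^bs_\mu^{-1}v$. Its reduction is
$\kappa(\phi,\psi)\omega_\la$, with trace $\kappa(\phi,\psi)D(\la)$.

Second, write $v=\pi_\mu g$ with $g:\wt T(\la)\to\wt T(\mu)$. Since
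$[\wt T(\mu)]_\mu$ has rank one, $gu=\epsilon\iota_\mu$. Now
$f=(x^{-1}uz_\mu\pi_\mu)\circ g$. The composite in the other order is
$x^{-1}\epsilon\,\iota_\mu z_\mu\pi_\mu$. Its reduction is $-c\,\omega_\mu$, with
trace $-cD(\mu)$.
\end{proof}

\begin{lemma}\label{sign}
If $\phi_0\ne0$ for some $\phi\in S$, then $D(\mu)/D(\la)<0$.
\end{lemma}

\begin{proof}
Let $|\la|=0$ and $|\mu|=m$. Define $\nu$ by $L'(\la)=L(\nu)$, and put $F=F_\nu$.
Then $F(L'(\la))$ is a skyscraper of rank one at the origin. Since $L'(\la)$ is a
subquotient of $M(\mu)$, we have $|\nu|\ge m$ and $I_\mu\ne0$.

By Lemma \ref{loc}(a), $S$ is the largest subobject of $F_\mu(M(\la))$ supported
at the origin. So it is a mixed Hodge structure with weights $\le-1$, and
$W_{-2}S=\{\phi:\phi_0=0\}$. Dually, $S'$ is the space of morphisms from
$F_\mu(\nabla(\la))$ to the skyscraper. So Hermitian duality gives an antilinear
bijection $S\to S'$, $\phi\mapsto\phi^\dagger$.

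On the open stratum, the decomposition (b) for $M(\la)$ is the orthogonal
decomposition of $\Hom(Y_\nu,V^{\ot n}\ot Y_\la)$ according to the simple
summands of $V^{\ot m}\ot Y_\la$. The functors $j_{!*}$, $j_!$ and $j_*$ are
local in the analytic topology and commute with external products. So (b) for
$M(\la)$ and $\nabla(\la)$ respects the Hodge structures and the Hermitian
duality, the latter up to a constant sign which we absorb into $\phi^\dagger$.

By adjunction, morphisms from $j_{m!}I_\mu$ and to $j_{m*}I_\mu$, whether of
perverse sheaves or of mixed Hodge modules, are given by their restrictions near
$U_m$. It follows that the evaluation map
\[
S\ot F(M(\mu))\to F(M(\la))
\]
is a morphism of mixed Hodge modules, and that $F(\phi^\dagger)$ is the Hermitian
adjoint of $F(\phi)$.

Choose $\phi$ whose class spans a line $\mathfrak l\subset\gr^W_{-1}S$ of pure
Hodge type, and put $c=c(\phi,\phi^\dagger)$. Then $F(\phi_0)$ embeds
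$\mathfrak l\ot F(L(\mu))$ in $F(\gr^1M(\la))$ as a Hodge submodule. The
polarization $\gamma s_1$ restricts on it to $\gamma c$ times the given form. So
$c\ne0$, and $\gamma c$ times the form of $I_\mu$ polarizes
$\mathfrak l\ot I_\mu$. By (H1), $\gamma^{b+1}c\,s_b$ polarizes
$\mathfrak l\ot F(\gr^bM(\mu))$.

We claim that $a=b+1$. The map $\chi\mapsto F(\chi_1)$ is a morphism of mixed
Hodge structures
\[
S\to\Hom\bigl(F(\gr^bM(\mu)),F(\gr^aM(\la))\bigr),
\]
and its target is pure of weight $b-a$. If $b-a\ne-1$, then by strictness $S$ and
$W_{-2}S$ have the same image. Now $\kappa(\chi,\psi)$ depends on $\chi$ only
through $F(\chi_1)$, and it vanishes for $\chi\in W_{-2}S$ by Lemma \ref{trace}.
So $\kappa$ would vanish identically. As $c\ne0$, this contradicts
Lemma \ref{trace}.

Thus $\beta=F(\phi_1):\mathfrak l\ot F(\gr^bM(\mu))\to F(\gr^aM(\la))$ is a
morphism of Hodge modules of weight $-a$, polarized by $\gamma^ac\,s_b$ and
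$\gamma^as_a$. Its adjoint $\beta^*$ for these polarizations satisfies
\[
\beta\beta^*=\kappa(\phi,\phi^\dagger)/c=-D(\mu)/D(\la).
\]
But $\beta$ factors through the orthogonal summand supported at the origin. There
it is a morphism of polarized Hodge structures to a line, and the two forms are
definite of the same sign on the Hodge type of that line. So $\beta\beta^*\ge0$.
Since $D(\mu)\neq0$, the lemma follows.
\end{proof}

Call a pair $(\la,\mu)$ {\em $r$-good} if $(-1)^rD(\mu)/D(\la)>0$. We prove by
induction on $m=|\mu|-|\la|$ that $(\la,\mu)$ is $r$-good in each of the
following cases:

(1) $L(\mu)$ occurs in $\gr^rM(\la)$;

(2) $[\Tor_r(L(\la))]_\mu\ne0$.

We may assume $|\la|=0$. Since $F_\mu(L(\la))$ is Hermitian self-dual, (2) is
equivalent to $[\Cotor^r(L(\la))]_\mu\ne0$. The case $L(\la)=\one$ of (2) is
Theorem \ref{parity}.

The cases $m=0$ and $r=0$ are clear, so let $m,r>0$. Write $G^k=\gr^kM(\la)$. The
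stalk of $F_\mu(M(\la))$ at the origin is zero. By (H2), $[\Tor_i(G^k)]_\mu$ is
pure of weight $-k-i$. So in the spectral sequence of the Jantzen filtration only
the first differential can be nonzero, and we get exact sequences
\[
0\to[\Tor_r(G^0)]_\mu\to[\Tor_{r-1}(G^1)]_\mu\to\dots\to[\Tor_0(G^r)]_\mu\to0.
\]
The first term is nonzero exactly in case (2), and the last exactly in case (1).

Suppose that $(\la,\mu)$ is not $r$-good. A nonzero middle term would give a
summand $L(\eta)$ of $G^k$, $0<k<r$, with $[\Tor_{r-k}(L(\eta))]_\mu\ne0$. Then
$0<|\eta|<m$. By induction $(\la,\eta)$ is $k$-good and $(\eta,\mu)$ is
$(r-k)$-good, a contradiction. So the middle terms vanish. For $r\ge2$ both end
terms then vanish too, as required.

For $r=1$ the two terms are isomorphic. Suppose they are nonzero, so that
$L(\mu)$ occurs in $G^1$. Costalks give an exact sequence of mixed Hodge
structures
\[
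S=[\Cotor^0(J^1M(\la))]_\mu\to[\Cotor^0(G^1)]_\mu\to[\Cotor^1(J^2M(\la))]_\mu .
\]
The middle term is nonzero and pure of weight $-1$. By (H2), the weight $-1$ part
of the last term is a subquotient of $[\Cotor^1(G^2)]_\mu$. If that space were
nonzero, induction would show as before that $(\la,\mu)$ is $3$-good, that is,
$1$-good. So the first map is surjective, and $\phi_0\ne0$ for some $\phi\in S$.
By Lemma \ref{sign}, $(\la,\mu)$ is $1$-good. This contradiction finishes the
proof of Theorem \ref{parity}. \qed

\section{Families of finite dimensional quasi-Hopf algebras}

In this section $O=\C[[h]]$, $k$ is its fraction field, and $K$ is an algebraic
closure of $k$. Let $H$ be a quasi-Hopf algebra over $O$, free of finite rank.
Put $H_0=H/hH$ and $H_K=H\ot_OK$. We first pass from the special fiber to the
generic one.

\begin{lemma}\label{open}
Let $\cC=\Rep(H_0)$. If $\Ext^3_{\cZ(\cC)}(\one,\one)=0$, then $H_K$ is Morita
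equivalent to $H_0\ot K$.
\end{lemma}

\begin{proof}
The category $\cC$ is an exact module category over
$\Rep(H_0\ot H_0^{\rm cop})$, with dual category $\cZ(\cC)$. Let $A_0$ be the
internal endomorphism algebra of a projective generator of $\cC$. Its modules
form $\cC$, and its bimodules form $\cZ(\cC)$. As an object $A_0$ is injective,
hence projective. So its bar resolution is a projective resolution, and its third
Hochschild cohomology is $\Ext^3_{\cZ(\cC)}(\one,\one)=0$.

Lift $A_0$ to a projective module $A$ over $H\ot H_0^{\rm cop}$. The tensor
powers of $A$ are projective, so the multiplication and all Hochschild cochains
of positive degree lift. Hence the multiplication can be made associative, order
by order in $h$. The unit lifts to a map $e:\one\to A$, as in the proof of
Lemma \ref{trace}. Left and right multiplication by $e$ are invertible, and the
preimage of $e$ under either is a unit for $A$.

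The category $\cM$ of $A$-modules carries commuting actions of $H$-modules and of
$\cC$. Modulo $h$ it is the regular bimodule category. Let $A'$ be the internal
endomorphism algebra, with respect to $\cC$, of a projective generator of $\cM$.
It is an $O$-free algebra in $H_0[[h]]$-modules, with module category $\cM$. The
other action gives a right exact monoidal functor $\Theta$ from $H$-modules to
$A'$-bimodules, which is an equivalence modulo $h$.

The bimodule $\Theta(H)$ is $O$-free. It is a projective generator with
endomorphism algebra $\End_H(H)$, because this holds modulo $h$. So $\Theta$ is
an equivalence, and it remains one over $K$.

It remains to see that $A'_K$ is exact. Any $A'_K$-module has a lattice over a
finite extension of $O$. The product of this lattice with a projective object of
$\cC$ has projective reduction, so it is projective.
\end{proof}

For the opposite direction we adapt Asano's theory of maximal orders \cite{re}.

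\begin{lemma}\label{order}
Let $A_K$ be an indecomposable exact algebra in $\Rep(H_K)$. After adjoining a
root of $h$, it has an $O$-form whose reduction is an indecomposable exact
algebra in $\Rep(H_0)$.
\end{lemma}

\begin{proof}
We may assume that $A_K$ comes from an algebra $A_k$ over $k$, which is simple.
By a lattice we mean an $H$-stable $O$-lattice in $A_k$, and by an order a
lattice which is a subalgebra. The product of lattices is associative. Orders
exist: take $O1+h^rX$ for a lattice $X$ and large $r$.

Consider the union of an increasing chain of orders. Its maximal divisible
submodule is an ideal of $A_k$. It is not all of $A_k$, since no order contains
$h^{-1}1$, so it is zero. As $O$ is complete, the union is finitely generated.
Hence there is a maximal order $A$.

Let $I\subset A$ be a nonzero ideal and $X$ a lattice. By maximality, each of the
conditions $XI\subset I$ and $IX\subset I$ implies $X\subset A$. So the
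conditions $IX\subset A$, $IXI\subset I$ and $XI\subset A$ are equivalent. Let
$I^{-1}$ be the largest $X$ satisfying them.

Let $\m$ be a maximal ideal of $A$. By 2.1, $hA$ contains a product of maximal
ideals; take a shortest one. As $\m$ is prime and contains $hA$, this product has
the form $X\m Y$. From $h^{-1}X\cdot\m Y\subset A$ we get
$\m Y\cdot h^{-1}X\subset A$. So $\m^{-1}$ contains $h^{-1}YX$, which is not
contained in $A$. Hence $\m\m^{-1}$ and $\m^{-1}\m$ are ideals larger than $\m$,
and both equal $A$.

It follows as usual that maximal ideals commute and that $hA$ is a product of
them. By the Chinese remainder theorem and completeness, two distinct factors
would split $A$ into a direct product. So $hA=\m^e$ for some $e$.

Let $t^e=h$. Then $\bigoplus_{i=0}^{e-1}t^{-i}\m^i$ is an order over $\C[[t]]$.
Its reduction $\bigoplus_i\m^i/\m^{i+1}$ is strongly graded by $\Z/e$, with
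simple component $A/\m$ of degree zero. Its largest nilpotent ideal is stable
under automorphisms, hence graded, hence zero. So the reduction is exact.

Bimodules over this order are the modules over a finite free $\C[[t]]$-algebra.
Distinct simple factors of the reduction would lie in distinct blocks of that
algebra modulo $t$. Blocks lift, so $A_K$ would be decomposable.
\end{proof}

\begin{lemma}\label{closed}
Let $\cS$ be a unitary fusion category. If $\Rep(H_K)$ is Morita equivalent to a
category with the Chevalley property and fusion part $\cS\ot K$, then $H_0$ is
admissible.
\end{lemma}

\begin{proof}
Let $A_K$ give this Morita equivalence. Let $A$ be an $O$-form as in
Lemma \ref{order}, with reduction $A_0$. Write the category of $A$-bimodules as
the modules over a finite free $O$-algebra $\Gamma$. Since $A_0$ is exact, tensor
products and internal Homs over $A_0$ are exact functors. Hence over $A$ these
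operations preserve $O$-free bimodules and commute with reduction. In particular,
$O$-free bimodules have duals.

Let $\Gamma'$ be the image of $\Gamma$ in the semisimple quotient of $\Gamma_k$.
By the Chevalley property, $\Gamma'$-lattices are closed under tensor products
and duals. So the $\Gamma'/h\Gamma'$-modules form a tensor subcategory $\cS_0$ of
the category of $A_0$-bimodules. It contains all simple objects, because the
kernel of $\Gamma\to\Gamma'$ is nilpotent.

After enlarging $k$, the pivotal structure of $\cS$ with positive dimensions
gives maps $X_k\to X_k^{**}$ for all $\Gamma'$-lattices $X$. By naturality, the
order of the pole of such a map is at most that for $X=\Gamma'$. But this order
doubles when $X$ is replaced by $X\ot_AX$. So there are no poles.

The pivotal dimension of the lattice $\Gamma'$ is a positive real number, hence a
unit of $O$. Reducing modulo $h$, we see that $\one$ is a direct summand of
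$P\ot P^*$ for a projective object $P$ of $\cS_0$. So $\cS_0$ is semisimple. By
Ocneanu rigidity \cite[Section 9.1]{egno}, $\cS_0\cong\cS$.
\end{proof}

We arrive at the second main theorem of the paper. A family of quasi-Hopf algebras
over an affine variety $X$ is a quasi-Hopf algebra over $\C[X]$ which is
projective of finite rank.

\begin{theorem}\label{family}
If one member of a family of quasi-Hopf algebras over a connected affine variety
is admissible, then all its members are Morita equivalent. In particular, this
holds if one member is basic, or is a pointed Hopf algebra.
\end{theorem}

\begin{proof}
Any two points are joined by a chain of curves, so we may assume that $X$ is a
smooth irreducible curve. Let $H_y$ be an admissible member and $H_z$ any member.
Completing at $y$ and at $z$ gives two embeddings of $\C(X)$ into $K$. They
differ by an automorphism of $K$ over $\C$, so we may identify the two geometric
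generic fibers. Call this fiber $H_K$.

By Theorem \ref{levi}(iii) and Lemma \ref{open}, $H_K$ is Morita equivalent to
$H_y\ot K$. By Lemma \ref{closed}, $H_z$ is admissible. So $H_K$ is also Morita
equivalent to $H_z\ot K$. Finally, $H_y$ and $H_z$ are defined over a countable
subfield of $\C$, and there is an isomorphism $K\cong\C$ fixing that subfield.
Hence $H_y$ and $H_z$ are Morita equivalent over $\C$.
\end{proof}

In the setting of \cite{eg} we get an explicit answer. We call $H$ a nilpotent
extension of $H/I$ if $I$ is a nilpotent quasi-Hopf ideal.

\begin{corollary}
Let $p>2$ be a prime. Let $H$ be obtained from a member of $RG(p)$ by finitely
many steps, each of which is a Morita equivalence, a finite dimensional nilpotent
extension, or a passage to another member of a connected family. Then $H$ is
Morita equivalent to the dual of a Hopf algebra from \cite[Theorem 1.3]{as}, to
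$H_\pm(p)$, or to some $A(q)$. In particular, $\dim H=p^N$ with
$N\in\{1,2,3,4,5,7\}$.
\end{corollary}

\begin{proof}
By Theorems \ref{levi}(ii) and \ref{family}, at each stage the representation
category is Morita equivalent to ${}^{\B(P)}{\rm Vec}_{\Z/p}^\omega$ for some $P$
and $\omega$. This is the representation category of a member of $RG(p)$. Now
apply \cite[Theorem 3.2 and Corollary 3.3]{eg}.
\end{proof}

For instance, let $q$ have prime order $p>3$. Then $u_q(\mathfrak{sl}_2)$ has no
proper finite dimensional nilpotent extension, even as a quasi-Hopf algebra.
Indeed, in \ref{pflevi} we may take for $\cD'$ its category of comodules. Then
$\cS={\rm Vec}_{\Z/p}$ and $V$ has rank two, while $V\oplus U$ has rank at most
two by \cite[Theorem 1.3]{as}.

\begin{remark}\label{last}
Theorem \ref{family} is in the spirit of Masuoka's result \cite{ma} that the first
known infinite families of pointed Hopf algebras consist of cocycle deformations.
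Morita equivalence cannot be replaced in it by twist equivalence \cite{eg1}.

Two questions remain. We have not proved Theorem \ref{parity} without unitarity,
which is used in Lemma \ref{sign} to make factorization orthogonal. Nor do we
know whether Theorems \ref{levi}(i) and \ref{family} hold with no admissibility
assumption. By Lemma \ref{open}, the latter would follow from the vanishing of
$\Ext^3_{\cZ(\cC)}(\one,\one)$ for every finite tensor category $\cC$ over $\C$.
\end{remark}

\begin{thebibliography}{EGNO}

\bibitem[AA]{aa} N. Andruskiewitsch and I. Angiono, On Nichols algebras over
basic Hopf algebras, Math. Z. 296 (2020).

\bibitem[AC]{ac} N. Andruskiewitsch and J. Cuadra, On the structure of
(co-Frobenius) Hopf algebras, J. Noncommut. Geom. 7 (2013).

\bibitem[AS]{as} N. Andruskiewitsch and H.-J. Schneider, Finite quantum groups
and Cartan matrices, Adv. Math. 154 (2000).

\bibitem[A]{a} I. Angiono, Basic quasi-Hopf algebras over cyclic groups, Adv.
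Math. 225 (2010).

\bibitem[AAM]{aam} I. Angiono, A. Ardizzoni and C. Menini, Cohomology and
coquasi-bialgebras in the category of Yetter--Drinfeld modules, arXiv:1509.04844.

\bibitem[AG]{ag} I. Angiono and C. Galindo, Pointed finite tensor categories over
abelian groups, arXiv:1707.05230.

\bibitem[AGI]{agi} I. Angiono and A. Garc\'ia Iglesias, Liftings of Nichols
algebras of diagonal type II: all liftings are cocycle deformations, Selecta
Math. 25 (2019).

\bibitem[AKM]{akm} I. Angiono, M. Kochetov and M. Mastnak, On rigidity of Nichols
algebras, J. Pure Appl. Algebra 219 (2015).

\bibitem[BB]{bb} A. Beilinson and J. Bernstein, A proof of Jantzen conjectures,
Adv. Soviet Math. 16 (1993).

\bibitem[Be]{be} Yu. Bespalov, Crossed modules and quantum groups in braided
categories, Appl. Categ. Structures 5 (1997).

\bibitem[BFS]{bfs} R. Bezrukavnikov, M. Finkelberg and V. Schechtman,
Factorizable sheaves and quantum groups, Lecture Notes in Math. 1691, Springer,
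1998.

\bibitem[BLV]{blv} A. Brugui\`eres, S. Lack and A. Virelizier, Hopf monads on
monoidal categories, Adv. Math. 227 (2011).

\bibitem[CSZ]{csz} K. Coulembier, M. Stroi\'nski and T. Zorman, Simple algebras
and exact module categories, arXiv:2501.06629.

\bibitem[DV1]{dv1} D. Davis and K. Vilonen, Mixed Hodge modules and real groups,
arXiv:2202.08797.

\bibitem[DV2]{dv2} D. Davis and K. Vilonen, Unitary representations of real
groups and localization theory for Hodge modules, arXiv:2309.13215.

\bibitem[EG1]{eg1} P. Etingof and S. Gelaki, On families of triangular Hopf
algebras, Int. Math. Res. Not. (2002).

\bibitem[EG2]{eg} P. Etingof and S. Gelaki, On radically graded finite
dimensional quasi-Hopf algebras, Mosc. Math. J. 5 (2005).

\bibitem[EG3]{eg3} P. Etingof and S. Gelaki, Liftings of graded quasi-Hopf
algebras with radical of prime codimension, J. Pure Appl. Algebra 205 (2006).

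\bibitem[EGNO]{egno} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, Tensor
categories, Amer. Math. Soc., 2015.

\bibitem[FSS]{fss} J. Fuchs, G. Schaumann and C. Schweigert, Eilenberg--Watts
calculus for finite categories and a bimodule Radford $S^4$ theorem, Trans. Amer.
Math. Soc. 373 (2020).

\bibitem[GHR]{ghr} C. Galindo, S.-M. Hong and E. Rowell, Generalized and
quasi-localizations of braid group representations, arXiv:1105.5048.

\bibitem[HS]{hs} I. Heckenberger and H.-J. Schneider, Hopf algebras and root
systems, Amer. Math. Soc., 2020.

\bibitem[HLYY]{hlyy} H.-L. Huang, G. Liu, Y. Yang and Y. Ye, On the
classification of finite quasi-quantum groups over abelian groups,
arXiv:2403.04455.

\bibitem[KS]{ks} M. Kapranov and V. Schechtman, Shuffle algebras and perverse
sheaves, arXiv:1904.09325.

\bibitem[Ma]{ma} A. Masuoka, Defending the negated Kaplansky conjecture, Proc.
Amer. Math. Soc. 129 (2001).

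\bibitem[Me]{me} E. Meir, Geometric perspective on Nichols algebras, J. Algebra
601 (2022).

\bibitem[P]{pre} On the Andruskiewitsch--Schneider conjecture, preprint,
arXiv:2612.22198.

\bibitem[R]{re} I. Reiner, Maximal orders, Academic Press, 1975.

\bibitem[Sa]{sa} M. Saito, Mixed Hodge modules, Publ. Res. Inst. Math. Sci. 26
(1990).

\bibitem[Sh]{sh} K. Shimizu, Non-degeneracy conditions for braided finite tensor
categories, Adv. Math. 355 (2019).

\end{thebibliography}
\end{document}
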